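# Exact Controllability of the Compressible Euler Equations in Several Space Dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract**

We consider the full compressible Euler equations in a bounded domain of $\mathbb R^d$, $d\ge2$, with an impermeable wall and controls confined to an open subset. The linearization at a rest state is not controllable, because entropy and vorticity do not move. We prove that the nonlinear system is nevertheless locally exactly controllable, provided that the control region touches every component of the wall and satisfies a geometric control condition for sound rays. In particular, any two rest states can be joined by a classical solution. The control first washes out entropy and vorticity, exactly and in finite time. It then removes the remaining potential flow, which obeys a quasilinear wave equation. The analysis rests on a decay estimate for the Neumann problem that survives small time-dependent perturbations of the principal coefficients.

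**Keywords:** compressible Euler equations, exact controllability, return method, geometric control condition.

## 1. Introduction

Exact controllability is well understood for two models of inviscid flow. For incompressible fluids it was proved by Coron [5] in two dimensions and by Glass [8] in three, with controls on any open part of the boundary that meets every boundary component. For one-dimensional compressible flow there is a theory of classical solutions (see [3,16]) and of entropy solutions with small variation (see [9,10]).

Much less is known for compressible flow in several dimensions. Nersisyan [17] obtained approximate controllability on the torus with a finite-dimensional force acting on the whole fluid. The viscous equations are locally controllable near a constant state with non-zero velocity [6]. Boundary stabilization of multi-dimensional quasilinear hyperbolic systems is studied in [23]. Irrotational isentropic flow obeys a quasilinear wave equation, and such equations are locally controllable under star-shapedness or convexity assumptions [24,25]. To our knowledge, exact controllability with localized controls has remained open for flows with vorticity or variable entropy, even when the entire boundary is controlled. There are two obstacles. The convected modes are frozen at a rest state. Moreover, the sound rays depend on the unknown solution, so the linear theory of Bardos, Lebeau and Rauch [2] cannot be applied by a direct perturbation argument.

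The present work solves the local problem under a geometric control condition. The plan comes from the traffic flow controller of Karafyllis, Bekiaris-Liberis and Papageorgiou [14]. Their feedback sets the convected Riemann variable to zero at the inlet. Since the velocity is positive, this variable vanishes identically after a finite time, and a closed, simpler subsystem remains. Here the convected variables are the entropy and the rotational part of the velocity, and the remaining subsystem is the wave equation for the potential. The motion needed for the washout is supplied by Coron's return method [5]. For the wave equation we use Russell's principle that stabilizability in both time directions gives controllability [18], as was done in [25]. The required robust decay estimate is proved with defect measures [7,15,21] and the superposition principle. A related strategy is used in [4] for Dirichlet conditions and time-independent coefficients.

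Section 2 describes the model and states the first main result (Theorem 2.1), which concerns potential flows. Section 3 states the controllability theorem (Theorem 3.1), and Section 4 gives examples. The main results are proved in Section 5, and Section 6 discusses what remains open. The auxiliary results are proved in the Appendix.

**Notation.**

* $D\subset\mathbb R^d$, $d\ge2$, is a bounded connected open set with smooth boundary and outward normal $\nu$, and $z(x)=\operatorname{dist}(x,\partial D)$. "Smooth" means $C^\infty$ up to the boundary. Subsets of $\bar D$ carry the relative topology.
* A *tangent field* is a smooth vector field $X$ on $\bar D$ with $X\cdot\nu=0$ on $\partial D$. We also write $X$ for the operator $X\cdot\nabla$.
* For a function on $I\times D$, where $I$ is a compact interval, $\|\psi\|_s$ is the supremum of its $H^s(J\times D)$ norms over the subintervals $J\subset I$ of length one. $H^s_\bullet(I)$ is the space of functions in $H^s(\mathbb R\times D)$ that vanish for $t\notin I$.
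* $\Box=\partial_t^2-\Delta$, and $\vartheta$ is a smooth cutoff on $[0,\infty)$, equal to $1$ near $0$ and supported in $[0,1)$.

## 2. The Compressible Euler Model

*2.I. Model Description*

The state $U=(p,u,S)$ consists of pressure, velocity and entropy. The density $\rho(p,S)>0$ is a smooth function on a connected open subset of $\mathbb R^2$, with $c^{-2}:=\partial\rho/\partial p>0$. The equations are

$$\frac{1}{\rho c^2}(\partial_t+u\cdot\nabla)p+\operatorname{div}u=0,\qquad \rho(\partial_t+u\cdot\nabla)u+\nabla p=0,\qquad (\partial_t+u\cdot\nabla)S=0, \tag{2.1}$$

$$u\cdot\nu=0\quad\text{on }\partial D. \tag{2.2}$$

Isentropic flow and the two-dimensional Saint-Venant equations are special cases. A *rest state* is a constant state $\bar U=(\bar p,0,\bar S)$. A smooth state is *admissible* if it satisfies the usual compatibility conditions: all the derivatives $\partial_t^ju$, $j\ge0$, computed formally from (2.1) are tangent to $\partial D$.

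Fix an open control region $\omega\subset\bar D$. A *controlled trajectory of class $C^k$* is a function $U\in C^k([0,T]\times\bar D)$ that satisfies (2.2), and satisfies (2.1) for $x$ outside a compact subset of $\omega$. The residual of (2.1) is the control: a mass source, a force and a heat source, all supported in $\omega$. The restriction of $U$ to $\bar D\setminus\omega$ solves the boundary control problem in which $\partial\omega$ is controlled and the rest of the boundary is a wall.

*2.II. Geometric Conditions*

A *ray* is a Lipschitz curve $x(t)$ in $\bar D$ with $|\dot x|=1$ a.e. such that, for every tangent field $X$,

$$\frac{d}{dt}\big(X(x)\cdot\dot x\big)=\dot x\cdot(\dot x\cdot\nabla)X(x) \tag{2.3}$$

in the sense of distributions. Rays are straight in $D$, reflect specularly, and may follow geodesics of $\partial D$. They correspond to the generalized broken bicharacteristics of [22]. We use two assumptions.

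**(H1)** $\omega$ meets every connected component of $\partial D$.

**(H2)** There is $T_0>0$ such that every ray of duration $T_0$ meets $\omega$.

Assumption (H1) is that of [5,8]. For strictly convex $D$, (H2) is the geometric control condition of [2]. In general it is somewhat stronger, because our rays may creep along concave parts of the wall.

*2.III. Convected Variables and Potential Form*

Fix a rest state $\bar U$ and rescale time so that $c(\bar p,\bar S)=1$. Let $h(p)=\int_{\bar p}^p\rho(q,\bar S)^{-1}dq$. We shall use the system with sources

$$\frac{1}{\rho c^2}(\partial_t+u\cdot\nabla)p+\operatorname{div}u=\sigma,\qquad (\partial_t+u\cdot\nabla)u+\frac{\nabla p}{\rho}=-\nabla\zeta,\qquad (\partial_t+u\cdot\nabla)S=0. \tag{2.4}$$

Following Weber's classical transformation, let $\varphi$ solve

$$(\partial_t+u\cdot\nabla)\varphi=\tfrac12|u|^2-h(p)-\zeta, \tag{2.5}$$

and put $\alpha=u-\nabla\varphi$. On any open set where $S=\bar S$ we have $\nabla p/\rho=\nabla h$, and hence

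$$(\partial_t+u\cdot\nabla)\alpha_i+\partial_iu\cdot\alpha=0. \tag{2.6}$$

Call an open subset of $\bar D$ *clean* if $S=\bar S$ and $\alpha=0$ on it. By (2.4) and (2.6), the flow of $u$ carries clean sets to clean sets, whatever $\sigma$ and $\zeta$ are.

If $\bar D$ is clean, then $u=\nabla\varphi$ and $\partial_\nu\varphi=0$. Where $\zeta=0$ we have $h=-\varphi_t-\frac12|\nabla\varphi|^2$, and the first equation of (2.4) reads $\mathcal N(\varphi)=-c^2\sigma$, where

$$\mathcal N(\varphi):=\varphi_{tt}+2\nabla\varphi\cdot\nabla\varphi_t+\sum_{i,j}\partial_i\varphi\,\partial_j\varphi\,\partial_i\partial_j\varphi-c^2\Delta\varphi . \tag{2.7}$$

Here $c^2$ is regarded as a function of $-\varphi_t-\frac12|\nabla\varphi|^2$. Conversely, every small $\varphi$ with $\partial_\nu\varphi=0$ defines a solution of (2.2), (2.4) with $\zeta=0$ and $\sigma=-\mathcal N(\varphi)/c^2$.

*2.IV. First Main Result*

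The next theorem turns approximate potential flows into exact controlled ones, without changing them outside a given time interval.

**Theorem 2.1:** *Assume (H2). There are a compact set $K_1\subset\omega$ and an integer $s_0$ such that, for every integer $s\ge s_0$, there are $T_2,\varepsilon_0,C_0>0$ with the following property. Let the length of $I$ be a positive integer multiple of $T_2$. Let $\varphi_0\in H^{s+2}(I\times D)$ and $g\in H^s_\bullet(I)$ satisfy $\partial_\nu\varphi_0=0$ and $\|\varphi_0\|_{s+2}+\|g\|_s\le\varepsilon_0$. Then there is $\psi\in H^{s+1}_\bullet(I)$ with $\partial_\nu\psi=0$ and $\|\psi\|_{s+1}\le C_0\|g\|_s$ such that*

$$\mathcal N(\varphi_0+\psi)=\mathcal N(\varphi_0)-g\quad\text{on }I\times(\bar D\setminus K_1). \tag{2.8}$$

**Remark 2.2:** The constants do not depend on the length of $I$. This allows us to use the theorem both to build a slow flushing flow and to remove the final acoustic disturbance.

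## 3. Controlling the Euler Equations

*3.I. Motivation for the Control Design*

For the linearization at $\bar U$, entropy and vorticity are constant in time outside $\omega$. No argument based on controllability or stabilizability of that linearization can therefore succeed. In the nonlinear system, however, a slow potential flow can bring every particle into $\omega$. We set $S-\bar S$ and $\alpha$ to zero there, and the particles stay clean afterwards. When all particles have been treated, only (2.7) remains.

*3.II. Exact Controllability*

**Theorem 3.1:** *Assume (H1) and (H2). Let a rest state $\bar U$, an integer $k\ge1$ and $\varepsilon>0$ be given. There are $T>0$, $\delta>0$ and an integer $r$ with the following property. For all admissible states $U_0,U_1$ with*

$$\|U_0-\bar U\|_{C^r(\bar D)}\le\delta,\qquad \|U_1-\bar U\|_{C^r(\bar D)}\le\delta,$$

*there is a controlled trajectory of class $C^k$ such that*

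$$U(0,\cdot)=U_0,\qquad U(T,\cdot)=U_1,\qquad \|U-\bar U\|_{C^k([0,T]\times\bar D)}\le\varepsilon .$$

**Corollary 3.2:** *Assume (H1) and (H2). For any two rest states $\bar U,\bar U'$ and any $k\ge1$, there are $T,\delta,r$ such that every admissible state within $\delta$ of $\bar U$ in $C^r$ can be steered in time $T$, by a controlled trajectory of class $C^k$, to every admissible state within $\delta$ of $\bar U'$ in $C^r$.*

**Remark 3.3:** Assumption (H1) is necessary. Particles on a component of $\partial D$ never leave it. If $\omega$ misses that component, the range of $S$ on it cannot change.

**Remark 3.4:** If $\bar\omega\ne\bar D$, the time $T$ must tend to infinity as $\varepsilon\to0$, since every particle whose entropy is to change has to reach $\omega$ at speed at most $\varepsilon$.

## 4. Illustrative Examples

*Control on the whole boundary.* Let $\Omega$ be a smooth bounded domain, let $D$ be a ball containing $\bar\Omega$, and let $\omega=\bar D\setminus\bar\Omega$. Assumption (H1) is clear. A ray that stays in $\bar\Omega$ is a segment, so (H2) holds. Every small smooth perturbation of $\bar U$ on $\bar\Omega$ extends to a small admissible state equal to $\bar U$ near $\partial D$. Hence (2.1) is locally exactly controllable in $\Omega$ from $\partial\Omega$, with no compatibility condition on the data.

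*Control near half of a sphere.* Let $D$ be the unit ball, and let $\omega$ be any neighborhood of the closed hemisphere $\{|x|=1,\ x_d\ge0\}$. Applying (2.3) to rotation fields shows that $x\wedge\dot x$ is constant along a ray.

If $|x\wedge\dot x|=1$, the ray is a great circle. Otherwise it is a polygon inscribed in a great circle, and consecutive vertices differ by a fixed angle in $(0,\pi]$. Every great circle has a closed half in the hemisphere, and the vertices cannot jump over that half. Chords are shorter than arcs, so (H2) holds with $T_0=2+2\pi$. Theorem 3.1 thus applies with an arbitrarily thin control region.

## 5. Proofs of Main Results

*5.I. Technical Results*

We need three auxiliary results, which are proved in the Appendix, and one known result. The first reduces (H2) to a statement about polynomials of bounded degree.

**Lemma 5.1:** *Assume (H2), and let $J$ be an open interval of length $T_0+1$. There are an integer $m\ge2$ and a non-empty open set $\omega_0$ with $\bar\omega_0\subset\omega$ such that no positive measure $\mu$ on $J\times\bar D\times\mathbb S^{d-1}$ has all of the following properties:*

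*(i) its marginal in $t$ is Lebesgue measure;*

*(ii) $\mu(J\times\omega_0\times\mathbb S^{d-1})=0$;*

*(iii) for every $F\in C_c^\infty(J\times\bar D)$ and every product $q(x,v)=\prod_{i=1}^{l}X_i(x)\cdot v$, with $0\le l\le m$ and tangent fields $X_i$,*

$$\int(\partial_t+v\cdot\nabla_x)(Fq)\,d\mu=0. \tag{5.1}$$

Fix a smooth function $a\ge0$ with $a=1$ on $\omega_0$ and $K_1:=\operatorname{supp}a\subset\omega$. For a vector field $V(t,x)$ tangent to $\partial D$ and a function $\beta(t,x)$, put

$$L_0=\partial_t^2+2V\cdot\nabla\partial_t+\sum_{i,j}V_iV_j\partial_i\partial_j-(1+\beta)\Delta,\qquad L=L_0+a\partial_t+a .$$

**Proposition 5.2:** *Assume (H2). There are integers $T_1,s_0$ such that, for every $s\ge s_0$, there are $\varepsilon_1,C>0$ and $\kappa\in(0,1)$ with the following property. Let $I=[0,\ell T_1]$ with $\ell\in\mathbb N$, and let $Q_i=((i-1)T_1,iT_1)\times D$. Let $V,\beta$ be smooth with $\|(V,\beta)\|_s\le\varepsilon_1$. Then every smooth $\psi$ that satisfies $\partial_\nu\psi=0$ and vanishes near $t=0$ obeys*

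$$\|\psi\|_{H^{s+1}(Q_i)}\le C\sum_{j\le i}\kappa^{i-j}\|L\psi\|_{H^s(Q_j)},\qquad 1\le i\le\ell. \tag{5.2}$$

We always take $s_0>(d+1)/2+3$. The next lemma is a version of the flushing lemma of Coron and Glass [5,8].

**Lemma 5.3:** *Assume (H1). There are a function $\theta\in C_c^\infty((0,1)\times\bar D)$, times $0<\tau_1<\dots<\tau_n<1$ and an open cover $O_1,\dots,O_n$ of $\bar D$ such that:*

* *$\partial_\nu\theta=0$, and $\Delta\theta(\tau,\cdot)$ is supported in a fixed compact subset of $\omega$;*
* *the flow $\Phi_\tau$ of $\nabla\theta$ satisfies $\Phi_{\tau_l}(\bar O_l)\subset\omega$ for every $l$.*

Finally, (2.2), (2.4) is a symmetric hyperbolic problem with a maximal non-negative boundary condition, and the boundary is characteristic of constant multiplicity. Its well-posedness is known (see [11,19,20]). We use it in the following weak form.

**Proposition 5.4 (known):** *For every $k\ge1$ there is $k'$ with the following property. Let $U^*$ solve (2.2), (2.4) on $[t',t'']\times\bar D$ with sources $(\sigma^*,0)$, where $U^*,\sigma^*\in C^{k'+1}$. Let states $U^j\to U^*(t')$ and functions $\zeta^j\to0$ converge in $C^{k'+1}$. Suppose that the derivatives $\partial_t^iu(t')$, $i\le k'$, computed formally from $U^j$ and the sources $(\sigma^*,\zeta^j)$ are tangent to $\partial D$. Then, for large $j$, the problem with these data has a $C^k$ solution on $[t',t'']$, and these solutions converge to $U^*$ in $C^k$.*

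*5.II. Proof of Theorem 2.1*

**Step 1: The linear problem.** Let $I=[0,\ell T_1]$, and let $V,\beta$ be as in Proposition 5.2. Take $g\in C_c^\infty((0,\ell T_1)\times\bar D)$. Using a cutoff in time, write $g=g_++g_-$, where $g_+$ vanishes after a middle slab $Q_i$ and $g_-$ vanishes before it. Solve the Neumann problems

$$(L_0+a\partial_t+a)\psi_+=g_+,\qquad (L_0-a\partial_t+a)\psi_-=g_-,$$

the first with zero initial data and the second with zero final data. The solutions are smooth [12].

Proposition 5.2 and its time reversal give $\|\psi_\pm\|_{s+1}\le C\|g\|_s$. They also show that the $H^{s+1}$ norms of $\psi_+$ on $Q_\ell$ and of $\psi_-$ on $Q_1$ are at most $C\kappa^{\ell/2}\|g\|_s$. Let $\eta_+(t)$ decrease from $1$ to $0$ inside the last slab, and let $\eta_-(t)$ increase from $0$ to $1$ inside the first. Put

$$Pg=\eta_+\psi_++\eta_-\psi_-,\qquad Rg=-[L_0,\eta_+]\psi_+-[L_0,\eta_-]\psi_- .$$

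Then $L_0Pg=g-Rg$ outside $K_1$. The commutators have order one, so $\|Rg\|_s\le C\kappa^{\ell/2}\|g\|_s$.

Choose $\ell_0\ge3$ so that this is at most $\frac12\|g\|_s$ for $\ell\ge\ell_0$, and put $T_2=\ell_0T_1$. The function $\psi=\sum_{j\ge0}PR^jg$ satisfies

$$\psi\in H^{s+1}_\bullet(I),\qquad\partial_\nu\psi=0,\qquad L_0\psi=g\ \text{ outside }K_1,\qquad\|\psi\|_{s+1}\le C_1\|g\|_s, \tag{5.3}$$

with $C_1$ independent of $\ell$. By smooth approximation and weak compactness, (5.3) is also solvable for every $g\in H^s_\bullet(I)$ and all $V,\beta\in H^s$ with $V\cdot\nu=0$ and $\|(V,\beta)\|_s\le\varepsilon_1/2$.

**Step 2: The nonlinear problem.** Write $L_\varphi$ for $L_0$ with $V=\nabla\varphi$ and $1+\beta=c^2$, so that $\mathcal N(\varphi)=L_\varphi\varphi$. Equation (2.8) is equivalent to

$$L_{\varphi_0+\psi}\psi=-g-(L_{\varphi_0+\psi}-L_{\varphi_0})\varphi_0\quad\text{outside }K_1.$$

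Let $\mathcal B$ be the set of $\psi\in H^{s+1}_\bullet(I)$ with $\partial_\nu\psi=0$ and $\|\psi\|_{s+1}\le2C_1\|g\|_s$. It is convex, and compact in $C^2(I\times\bar D)$. For $\tilde\psi\in\mathcal B$, let $\mathcal F(\tilde\psi)$ be the set of $\psi\in\mathcal B$ such that

$$L_{\varphi_0+\tilde\psi}\psi=-g-(L_{\varphi_0+\tilde\psi}-L_{\varphi_0})\varphi_0\quad\text{outside }K_1.$$

Since $H^s$ is an algebra, the last term belongs to $H^s_\bullet(I)$ and has norm at most $C\|\varphi_0\|_{s+2}\|\tilde\psi\|_{s+1}$. By (5.3), $\mathcal F(\tilde\psi)$ is therefore non-empty when $\varepsilon_0$ is small. It is convex, and the graph of $\mathcal F$ is closed in the $C^2$ topology. The Kakutani–Fan–Glicksberg theorem gives a fixed point. This proves the theorem with $C_0=2C_1$. ◁

*5.III. Proofs of Theorem 3.1 and Corollary 3.2*

**Proof of Theorem 3.1:** We begin with three reductions.

First, it suffices to construct finitely many consecutive $C^k$ solutions of (2.1), (2.2) outside a compact set $K\subset\omega$ whose values match there at the junction times. Indeed, (2.1) expresses time derivatives through space derivatives, so the pieces form a $C^k$ solution $\hat U$ outside $K$. If $\chi_1$ is a cutoff supported in $\omega$ and equal to $1$ near $K$, then

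$$(1-\chi_1)\hat U+\chi_1\big((1-t/T)U_0+(t/T)U_1\big)$$

is a controlled trajectory. For $T\ge1$, its distance from $\bar U$ is bounded by a constant times the distances of $\hat U,U_0,U_1$ from $\bar U$.

Second, the symmetry $(t,u)\mapsto(-t,-u)$ reduces the problem to the case $U_1=\bar U$.

Third, it suffices to find $T$ such that, for every sequence of admissible states $U_0\to\bar U$ in $C^\infty$, the construction succeeds for all sufficiently late terms. We omit the index of the sequence.

The construction consists of finitely many operations, whose number is fixed by Lemma 5.3. Each operation yields convergence in a prescribed $C^j$ norm from convergence in a $C^{j'}$ norm, with $j'$ depending only on $j$. Fix $s'\ge s_0$ with $H^{s'+1}\subset C^{k+1}$ in dimension $d+1$, and let $T_2'$ be the corresponding time in Theorem 2.1. Then fix $s\ge s_0$ so large that, starting from a reference potential in $H^{s+1}$, the last operation of Step 2 yields convergence in $C^{s'+2}$. Below, "converges" refers to the norm needed by the next operation.

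**Step 1: A reference flow.** Let $1/M$ be a large multiple of the time $T_2$ associated with $s$. On $I=[0,1/M]$ put

$$\varphi_0(t,x)=M\theta(Mt,x),\qquad g=\mathcal N(\varphi_0)+c^2\Delta\varphi_0 .$$

Then $\|\varphi_0\|_{s+2}=O(M)$. Each of the three terms of $g$ is $O(M^3)$, so $\|g\|_s=O(M^3)$. Theorem 2.1 gives $\varphi^*=\varphi_0+\psi$ with $\|\psi\|_{s+1}=O(M^3)$ and $\mathcal N(\varphi^*)$ supported in a fixed compact subset of $\omega$. Extend $\varphi^*$ by zero in time. It defines a solution $U^*$ of (2.2), (2.4) with sources $(\sigma^*,0)$, which equals $\bar U$ for $t\le0$ and for $t\ge1/M$.

The velocity of $U^*$ is $M\nabla\theta(Mt,x)+O(M^3)$. By Gronwall's lemma, its flow at time $t_l=\tau_l/M$ tends uniformly to $\Phi_{\tau_l}$ as $M\to0$. Choose a smooth $\chi$, supported in $\omega$, that equals $1$ on an open neighborhood $\omega_1$ of $\bigcup_l\Phi_{\tau_l}(\bar O_l)$. Fix $M$ so small that the reference flow at time $t_l$ maps $\bar O_l$ into $\omega_1$ for every $l$, and that $U^*-\bar U$ is as small in $C^k$ as required. Put $t_0=0$ and $t_{n+1}=T=1/M+T_2'$.

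For a function $\gamma$ on $\partial D$ supported in $\operatorname{supp}\chi$, define

$$\mathcal R\gamma(x)=-z(x)\,\vartheta(z(x)/z_0)\,\gamma(x'),$$

where $x'$ is the boundary point nearest to $x$. Then $\partial_\nu\mathcal R\gamma=\gamma$. For small fixed $z_0$, all these functions are supported in a compact set $K_2\subset\omega$ that contains $\operatorname{supp}\chi$ and satisfies $K_2\cap\partial D=\operatorname{supp}\chi\cap\partial D$.

**Step 2: Cleaning.** On each interval $[t_l,t_{l+1}]$ we solve (2.2), (2.4), (2.5) with $\sigma=\sigma^*$ and a function $\zeta$ supported in $K_2$. We show by induction that the solution exists and converges to $(U^*,\varphi^*)$.

On $[0,t_1]$, start from $U_0$ and $\varphi=0$, with $\zeta=0$. Proposition 5.4 applies, because $U_0$ is admissible and $\sigma^*$ vanishes for $t\le0$. The convergence of $\varphi$ follows by integrating (2.5) along particle paths.

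At time $t_l$, $1\le l\le n$, keep $p$ and make the replacements

$$S\leftarrow S-\chi(S-\bar S),\qquad \varphi\leftarrow\varphi+\mathcal R(\chi\alpha\cdot\nu),\qquad u\leftarrow u-\chi\alpha+\nabla\mathcal R(\chi\alpha\cdot\nu). \tag{5.4}$$

The new velocity is tangent to $\partial D$, and nothing changes outside $K_2$. Both $S-\bar S$ and $\alpha$ are multiplied by $1-\chi$. Hence $\omega_1$ becomes clean, and clean sets stay clean. Since $S-\bar S$ and $\alpha$ converge to zero, the new data still converge to the reference data.

It remains to restore the compatibility conditions. We seek

$$\zeta=\sum_{i<k'}\frac{(t-t_l)^i}{i!}\,\zeta_i(x),$$

with $k'$ given by Proposition 5.4 for the current stage. The formal derivative $\partial_t^{i+1}u(t_l)$ equals $W_i-\nabla\zeta_i$. Here $W_i$ is a local differential expression in the new state, in $\sigma^*$ and in $\zeta_0,\dots,\zeta_{i-1}$.

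Near any point of $\partial D\setminus K_2$, the new state and the sources agree with those of the preceding stage, so $W_i\cdot\nu=0$ there. We may therefore define recursively $\zeta_i=\mathcal R(W_i\cdot\nu)$. This enforces the compatibility conditions. Also $\zeta_i\to0$, because the reference solution satisfies these conditions with $\zeta=0$. Proposition 5.4 now gives the solution on $[t_l,t_{l+1}]$ and its convergence.

**Step 3: Washout.** The flow of the piecewise regular tangent velocity $u$ consists of homeomorphisms of $\bar D$, and it converges uniformly to the reference flow. For late terms of the sequence, it thus maps $O_l$ into $\omega_1$ at time $t_l$. By (5.4) and Section 2.III, the image of $O_l$ is clean from then on. The sets $O_l$ cover $\bar D$, so

$$S=\bar S,\qquad u=\nabla\varphi\qquad\text{on }(t_n,T]\times\bar D .$$

**Step 4: Removal of the potential flow.** On $I'=[1/M,T]$ we have $\sigma^*=0$ and $\varphi\to0$ in $C^{s'+2}$. Moreover, $\partial_\nu\varphi=0$, and $\mathcal N(\varphi)=0$ outside $K_2$. Let $\eta(t)$ equal $1$ near $1/M$ and $0$ near $T$. Then

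$$g=\mathcal N(\eta\varphi)-\eta\,\mathcal N(\varphi)$$

belongs to $H^{s'}_\bullet(I')$ and tends to zero. Theorem 2.1 gives $\psi\to0$ in $H^{s'+1}_\bullet(I')$ such that

$$\mathcal N(\eta\varphi+\psi)=\eta\,\mathcal N(\varphi)=0\quad\text{outside }K_1\cup K_2 .$$

On $I'$, replace the solution by the flow with potential $\eta\varphi+\psi$. Outside $K_1\cup K_2$ it matches the previous solution at $t=1/M$, and it equals $\bar U$ at $t=T$. All pieces solve (2.1) outside a fixed compact subset of $\omega$ and converge there to $U^*$ in $C^k$. The first reduction completes the proof. ◁

**Proof of Corollary 3.2:** Call two rest states equivalent if a controlled trajectory of class $C^k$ joins them. Trajectories can be reversed, and they can be concatenated by the first reduction above, so this is an equivalence relation. Its classes are open by Theorem 3.1. The set of rest states is connected, so there is only one class. Applying Theorem 3.1 at $\bar U$ and at $\bar U'$ gives the result. ◁

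## 6. Concluding Remarks

The full compressible Euler equations are locally exactly controllable near every rest state, in every dimension $d\ge2$, under (H1) and (H2). The convected variables are removed exactly by washout, which reduces the problem to a scalar quasilinear wave equation. That equation is controlled under a condition on rays alone.

The result concerns classical solutions, and it loses derivatives between the data and the trajectory. Assumption (H1) is necessary, but we do not claim that (H2) is. It remains to decide whether creeping rays can be omitted from (H2), and whether large excursions can overcome trapped rays. A feedback version of the construction would also be of interest.

## Appendix

**Proof of Lemma 5.1:** Suppose that the lemma is false. Exhaust $\omega$ by increasing open sets whose closures lie in $\omega$, let $m\to\infty$, and take a weak limit of the corresponding measures. The limit $\mu$ satisfies (i), vanishes over $\omega$, and satisfies (5.1) for products of any length.

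Let $\varrho$ be smooth, positive in $D$ and equal to $z$ near $\partial D$. The fields $\varrho e_j$ and $\partial_i\varrho\,e_j-\partial_j\varrho\,e_i$ are tangent, and every tangent field is a combination of them with smooth coefficients. Denote them by $X_1,\dots,X_N$, and put

$$\pi(x,v)=(x,\,X_1(x)\cdot v,\dots,X_N(x)\cdot v).$$

For $x\in D$, $\pi(x,v)$ determines $v$. For $x\in\partial D$, it determines the tangential part of $v$.

Polynomials are dense in $C^1$ on compact sets. Hence (5.1) says that the image $\lambda_t\otimes dt$ of $\mu$ under $\pi$ solves a continuity equation in $\mathbb R^{d+N}$. Its velocity field is bounded: it is the conditional expectation, given $(t,\pi)$, of

$$\big(v,\ v\cdot(v\cdot\nabla)X_1,\dots,v\cdot(v\cdot\nabla)X_N\big).$$

By the superposition principle [1, Lemma 8.1.2 and Theorem 8.2.1], $\lambda_t$ is, for a.e. $t$, the law at time $t$ of a random Lipschitz integral curve $(x(t),y(t))$ of this field. Almost every such curve has $x(t)\in\bar D\setminus\omega$ for all $t$.

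Consider the times at which $x(t)\in\partial D$. The components of $y$ associated with $\varrho e_j$ vanish at these times, so their derivatives vanish at almost all of them. These derivatives are the conditional expectations of $(v\cdot\nabla\varrho)v_j$. It follows that the conditional expectation of $(v\cdot\nu)^2$ vanishes.

Thus, for almost every curve and almost every $t$, the conditional law of $v$ is a point mass, whether or not $x(t)\in\partial D$. Consequently $|\dot x|=1$ and $y_i=X_i(x)\cdot\dot x$, and (2.3) holds for $X_1,\dots,X_N$. By the Leibniz rule it holds for all tangent fields. We have found a ray of duration greater than $T_0$ that avoids $\omega$, contrary to (H2). ◁

**Proof of Proposition 5.2:** Let $m$ be given by Lemma 5.1, and take $s_0>m+3+(d+1)/2$. Choose an integer $T_1$ larger than both $T_0+2$ and twice the intrinsic diameter of $D$. Put $Q=(0,T_1)\times D$. All functions $\psi$ below are smooth and satisfy $\partial_\nu\psi=0$. Define

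$$E(\psi)=\int_D\Big(\psi_t^2+(1+\beta)|\nabla\psi|^2-(V\cdot\nabla\psi)^2+a\psi^2\Big)dx,\qquad e_r(t)=\sum_{j\le r}E(\partial_t^j\psi)(t).$$

For small coefficients, $E$ is equivalent to $\|\psi\|_{H^1(D)}^2+\|\psi_t\|_{L^2(D)}^2$.

**Step 1: Basic estimates.** Let $f=L\psi$. Take either $r=m$ and $\epsilon=\|(V,\beta)\|_{C^{m+2}(\bar Q)}$, or $r=s$ and $\epsilon=\|(V,\beta)\|_{H^s(Q)}$. For small $\epsilon$, Sobolev product estimates give

$$\|[\partial_t^j,L]\psi\|_{H^{r-j}(Q)}\le C\epsilon\|\psi\|_{H^{r+1}(Q)},\qquad j\le r. \tag{A.1}$$

Multiply $L\partial_t^j\psi$ by $2\partial_t^{j+1}\psi$ and integrate. There are no boundary terms, because $V\cdot\nu=0$ and $\partial_\nu\partial_t^j\psi=0$. With norms taken on $Q$, we obtain

$$\Big|e_r(t)-e_r(0)+2\sum_{j\le r}\int_0^t\!\!\int_Da(\partial_t^{j+1}\psi)^2\Big|\le C\big(\|f\|_{H^r}+\epsilon\|\psi\|_{H^{r+1}}\big)\|\psi\|_{H^{r+1}}. \tag{A.2}$$

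Next apply elliptic regularity for the Neumann problem of $-\Delta+a$ to $\partial_t^j\psi$, successively for $j=r-1,\dots,0$. This gives

$$\|\psi\|^2_{H^{r+1}}\le C\Big(\int_0^{T_1}e_r\,dt+\|f\|^2_{H^r}+\epsilon^2\|\psi\|^2_{H^{r+1}}\Big).$$

Combining the last two estimates, we get for small $\eps$... 

$$\sup_te_r(t)+\|\psi\|^2_{H^{r+1}(Q)}\le C\big(e_r(0)+\|f\|^2_{H^r(Q)}\big). \tag{A.3}$$

**Step 2: Contraction at level $m$.** We claim that there are $\kappa_0<1$ and $C$ such that

$$e_m(T_1)\le\kappa_0e_m(0)+C\|L\psi\|^2_{H^m(Q)} \tag{A.4}$$

whenever $(V,\beta)$ is small enough in $C^{m+2}$. Otherwise there are operators $L_k$ with $(V_k,\beta_k)\to0$ in $C^{m+2}$, and functions $\psi_k$ with $f_k=L_k\psi_k$, such that

$$e_m(T_1)>(1-1/k)e_m(0)+k\|f_k\|^2_{H^m},\qquad e_m(0)+\|f_k\|_{H^m}^2=1 .$$

By (A.3), $\psi_k$ is bounded in $H^{m+1}(Q)$ and $f_k\to0$ in $H^m(Q)$. By (A.2),

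$$e_m(t)\to1\ \text{uniformly},\qquad \sqrt a\,\partial_t^{j+1}\psi_k\to0\ \text{in }L^2(Q)\quad(j\le m). \tag{A.5}$$

Let $\psi$ be a weak limit. Then $\Box\psi+a\psi=0$, and $\psi_t=0$ where $a>0$. Hence $\Box\psi_t=0$. The Holmgren–John theorem [13] and the choice of $T_1$ give $\psi_t=0$ for $t$ near $T_1/2$. There $(-\Delta+a)\psi=0$, so $\psi=0$. By uniqueness for the mixed problem, $\psi=0$ on $Q$. Along a subsequence, $\psi_k$ therefore tends to zero weakly in $H^{m+1}(Q)$ and strongly in $H^m(Q)$. Steps 3 and 4 derive a contradiction.

**Step 3: The boundary traces tend to zero.** Let $w=Z_1\cdots Z_m\psi_k$, where each $Z_i$ is $\partial_t$ or a tangent field. Then $w$ is bounded in $H^1(Q)$ and tends to zero in $L^2(Q)$, and $L_kw$ is bounded in $L^2(Q)$.

Since $\partial_\nu\psi_k=0$, the trace of $\partial_\nu w$ is the trace of a differential operator of order $m$ applied to $\psi_k$. Thus the traces of $w$ and $\partial_\nu w$ are bounded in $H^{1/2}$ and tend to zero in $L^2$.

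Pass to a subsequence along which $\partial_iw\,\partial_jw$ converges to a measure $\mathfrak m_{ij}$ on $(0,T_1)\times\bar D$, for $0\le i,j\le d$, where $\partial_0=\partial_t$. Multiplying $L_kw$ by $Fw$, with $F\in C_c^\infty((0,T_1)\times\bar D)$, gives

$$\mathfrak m_{00}=\sum_{j\ge1}\mathfrak m_{jj}. \tag{A.6}$$

Now multiply $L_kw$ by $\eta(t)\,Y\cdot\nabla w$, where $\eta\in C_c^\infty(0,T_1)$ and $Y=z\vartheta(z/\delta)\nabla z$. There are no boundary terms, because $Y=0$ on $\partial D$. After integration by parts, the terms containing $V_k$ or $\beta_k$ tend to zero, and

$$\int\Box w\;\eta\,Y\cdot\nabla w=\int\Big(-\eta'w_t\,Y\cdot\nabla w+\frac\eta2\operatorname{div}Y\,(w_t^2-|\nabla w|^2)+\eta\sum_{i,j\ge1}\partial_iY_j\,\partial_iw\,\partial_jw\Big).$$

Using (A.6) and $|Y|\le C\delta$, we get

$$\Big|\sum_{i,j\ge1}\int\eta\,\partial_iY_j\,d\mathfrak m_{ij}\Big|\le C\delta .$$

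As $\delta\to0$, $\nabla Y$ stays bounded and converges pointwise to $\nu\otimes\nu$ on $\partial D$ and to $0$ in $D$. Hence $\sum\nu_i\nu_j\mathfrak m_{ij}$ gives no mass to the boundary. For $W=\eta w$ this means

$$\lim_{\delta\to0}\ \limsup_{k\to\infty}\ \|\partial_zW\|_{L^2(z<\delta)}=0. \tag{A.7}$$

Let $\Lambda=(1-\partial_t^2-\Delta_{\partial D})^{1/2}$ on $\mathbb R\times\partial D$. Integrating $\partial_z[\vartheta(z/\delta)(\Lambda W,W)]$ in normal coordinates gives

$$\|W\|^2_{H^{1/2}(\mathbb R\times\partial D)}\le C\|W\|_{H^1}\big(\|\partial_zW\|_{L^2(z<\delta)}+\delta^{-1}\|W\|_{L^2}\big).$$

By (A.7), the trace of $\eta\psi_k$ therefore tends to zero in $H^{m+1/2}$. Its first normal derivative vanishes on the boundary.

We also have $\Box(\eta\psi_k)\to0$ in $H^{m-1}(Q)$. Near the boundary, this expresses $\partial_z^j(\eta\psi_k)$, for $2\le j\le m$, as a second-order tangential operator applied to $\partial_z^{j-2}(\eta\psi_k)$, plus a term that tends to zero in $H^{m+1-j}$. By induction, the trace of $\partial_z^j(\eta\psi_k)$ tends to zero in $H^{m+1/2-j}$ for every $j\le m$. Lifting these traces, we obtain

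$$\tilde\psi_k\in H_0^{m+1}(Q),\qquad \eta\psi_k-\tilde\psi_k\to0\ \text{ in }H^{m+1}(Q). \tag{A.8}$$

**Step 4: The defect measure.** Choose $J$ of length $T_0+1$ with $\bar J\subset(0,T_1)$, and take $\eta=1$ on $J$. Extended by zero, $\tilde\psi_k$ tends weakly to zero in $H^{m+1}(\mathbb R^{1+d})$. By [7,21], a subsequence has a microlocal defect measure. This measure is carried by $\{\tau^2=|\xi|^2\}$, because $\Box\tilde\psi_k\to0$ in $H^{m-1}$.

Weight it by $\tau^{2m+2}$ and push it forward by $v=-\xi/\tau$. By (A.8), we obtain a positive measure $\mu$ on $J\times\bar D\times\mathbb S^{d-1}$ such that

$$\int F\,\partial^\gamma\psi_k\,\partial^{\gamma'}\psi_k\to\int F\,(1,-v)^{\gamma+\gamma'}d\mu \tag{A.9}$$

for $F\in C_c^\infty(J\times\bar D)$ and space-time multi-indices with $|\gamma|=|\gamma'|=m+1$. By (A.5), the measure $2\mu$ has properties (i) and (ii) of Lemma 5.1.

To check (iii), put $w=\partial_t^m\psi_k$ and $w'=X_1\cdots X_l\,\partial_t^{m-l}\psi_k$. In $L^2(Q)$ we have

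$$L_kw=o(1),\qquad L_kw'=-[\Delta,X_1\cdots X_l]\,\partial_t^{m-l}\psi_k+o(1).$$

Integration by parts gives

$$\int F\,(w'_t\,L_kw+w_t\,L_kw')=-\int F_t\,(w_tw'_t+\nabla w\cdot\nabla w')+\int\nabla F\cdot(w_t\nabla w'+w'_t\nabla w)+o(1). \tag{A.10}$$

We justify the $o(1)$.

* The terms containing $a$ tend to zero by (A.5) and the convergence $w,w'\to0$ in $L^2$.
* The interior terms containing $V_k$ or $\beta_k$ are bounded, after integration by parts, by $C\|(V_k,\beta_k)\|_{C^1}\|\psi_k\|^2_{H^{m+1}}$.
* Since $V_k\cdot\nu=0$ and $\partial_\nu w=0$, the only boundary term is the integral of $F(1+\beta_k)\,w_t\,\partial_\nu w'$. By Step 3, the trace of $w_t$ tends to zero locally in $H^{-1/2}$, while that of $\partial_\nu w'$ is bounded in $H^{1/2}$.

By (A.9), the left side of (A.10) tends to $2(-1)^l\int F\,v\cdot\nabla_xq\,d\mu$. The right side tends to $-2(-1)^l\int(F_t+v\cdot\nabla F)\,q\,d\mu$. This is (5.1). Hence $2\mu$ contradicts Lemma 5.1, and (A.4) is proved.

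**Step 5: Higher derivatives.** Let $s\ge s_0$, so that $H^s(Q)\subset C^{m+2}(\bar Q)$. Apply (A.4) to $\partial_t^j\psi$ for $0\le j\le s-m$, and add the results. The sum $e$ of the corresponding energies is equivalent to $e_s$. By (A.1) and (A.3) with $r=s$,

$$e(T_1)\le(\kappa_0+C\epsilon^2)\,e(0)+C\|L\psi\|^2_{H^s(Q)} .$$

Choose $\varepsilon_1$ so small that $\kappa_0+C\epsilon^2\le(1+\kappa_0)/2$ on every slab. Iterating over the slabs, starting from $e(0)=0$, and using (A.3) on $Q_i$ gives (5.2). ◁

**Proof of Lemma 5.3:** Fix a ball $B$ with $\bar B\subset\omega\cap D$. Let $\mathcal H$ be the vector space of smooth functions $\theta$ on $\bar D$ with $\partial_\nu\theta=0$ and $\operatorname{supp}\Delta\theta\subset B$. Let $\mathcal M$ be $D$ or a component of $\partial D$. We claim that, for $x\in\mathcal M\setminus\omega$, the vectors $\nabla\theta(x)$, $\theta\in\mathcal H$, fill the tangent space $T_x\mathcal M$.

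Otherwise some non-zero $e\in T_x\mathcal M$ is orthogonal to all of them. Let $G(x,y)$ be the Neumann function of $D$, and put $G_e(y)=e\cdot\nabla_xG(x,y)$. This function is harmonic in $D\setminus\{x\}$, and it is integrable because $|\nabla_xG|\le C|x-y|^{1-d}$. Every smooth $\theta$ with $\partial_\nu\theta=0$ satisfies

$$e\cdot\nabla\theta(x)=-\int_DG_e\,\Delta\theta\,dy .$$

Thus $G_e$ is orthogonal to all functions in $C_c^\infty(B)$ with mean zero. It is constant on $B$, and by analyticity on the connected set $D\setminus\{x\}$. Then $e\cdot\nabla\theta(x)=0$ for every smooth $\theta$ with $\partial_\nu\theta=0$. This is impossible, since $e\in T_x\mathcal M$ is non-zero. The claim follows.

Consider the points of $\mathcal M$ that some finite concatenation of flows of fields $\nabla\theta$, $\theta\in\mathcal H$, carries into $\omega$. They form an open set, which is non-empty by (H1). It is also closed in $\mathcal M$. Indeed, by the claim and the inverse function theorem, the concatenations carry any $x\in\mathcal M\setminus\omega$ to every point of a neighborhood of $x$ in $\mathcal M$. Since $\mathcal M$ is connected, every point of $\bar D$ can be carried into $\omega$.

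By continuity and compactness, there are an open cover $O_1,\dots,O_n$ of $\bar D$ and $n$ concatenations, the $l$-th of which carries $\bar O_l$ into $\omega$. Run each concatenation followed by its inverse, one after another. Realize every individual flow on its own subinterval of $(0,1)$, with a smooth compactly supported amplitude. This defines $\theta$, and $\tau_l$ is the time at which the $l$-th concatenation is completed. ◁
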